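\documentclass{article}
\usepackage[british]{babel}
\usepackage[a4paper,body={15cm,23cm}]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
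\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}
\title{Elliptic curves over $\QQ$ of rank zero or one\\ over a given number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every number field $K$, infinitely many elliptic curves $E$ defined over $\QQ$ satisfy $E(K)=0$.
We answer Poonen's question on curves of rank one over both $\QQ$ and $K$ affirmatively whenever some prime has only one place in $K$, and we decide it for all $K$ under the usual parity and finiteness conjectures.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field and let $E$ be an elliptic curve defined over $\QQ$.
We keep $K$ fixed and ask how small $E(K)$ can be made by choosing $E$.
If curves defined over $K$ are allowed, then $E(K)=0$ occurs by a theorem of Mazur and Rubin~\cite{MR}.
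A curve over $\QQ$ is more rigid.
Its Selmer groups over the Galois closure of $K$ are Galois modules, and all their constituents have to be controlled at once using only rational parameters.

In the statements below, \textbf{infinitely many curves means infinitely many $j$-invariants}.
\textbf{No conjecture is assumed}, except in part~(b) of Theorem~\ref{signs_thm}.

\begin{thm}\label{zero_thm}
For every number field $K$ there are infinitely many elliptic curves $E/\QQ$ such that $E(K)=0$ and $\Sha(E/K)[2^\infty]$ is finite.
\end{thm}

Poonen~\cite{Poo} proved that $\ZZ$ is diophantine in the ring of integers of $K$ if there is an $E/\QQ$ with $\rk E(\QQ)=\rk E(K)=1$, and he asked whether every $K$ has such a curve.
One cannot expect this without exception: the parity conjecture forces every $E/\QQ$ to have even rank over $\QQ(\sqrt{-3},\sqrt{13})$, see~\cite{KD}.
The next theorem gives a positive answer for the generic field of each degree.

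\begin{thm}\label{one_thm}
Suppose that some prime number has exactly one place above it in $K$.
Then there are infinitely many elliptic curves $E/\QQ$ such that $E(K)=E(\QQ)\cong\ZZ$ and $\Sha(E/K)[2^\infty]$ is finite.
This applies to all fields of prime degree and, for every $n$, to all fields of degree $n$ whose Galois closure has group $S_n$.
\end{thm}

For a general field, let $L$ be the Galois closure of $K$ and let $G=\Gal(L/\QQ)$.
Say that $E_0/\QQ$ has \emph{the right signs for $K$} if its root number is $w(E_0)=-1$, while $w(E_0,\rho)=+1$ for each non-trivial orthogonal irreducible constituent $\rho$ of $\Ind_{\Gal(L/K)}^G1$.
These signs are products of local terms, and they turn out to be the only obstruction.

\begin{thm}\label{signs_thm}
Let $K$ be any number field.
\begin{enumerate}[nosep,label=(\alph*)]
\item Suppose that $E_0$ has the right signs for $K$. If $E_0$ is semistable, or if all decomposition groups in $G$ are cyclic, then the conclusion of Theorem~\ref{one_thm} holds.
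\item Assume, for all $E/\QQ$, that $\Sha(E/L)[2^\infty]$ is finite and that the parity conjecture holds for the twists of $E$ by orthogonal representations of $G$. Then there is an $E/\QQ$ with $\rk E(\QQ)=\rk E(K)=1$ if and only if some curve has the right signs for $K$.
\end{enumerate}
\end{thm}

The unconditional statements all come from a result that prescribes the Selmer representation $\VV(E)=\QQ_2\otimes\varprojlim_n\Sel_{2^n}(E/L)$ of $G$, which contains $E(L)\otimes\QQ_2$.

\begin{thm}\label{galois_thm}
Let $L/\QQ$ be a finite Galois extension with group $G$.
Let $\Sigma$ be a finite set of primes and, for $v\in\Sigma$, let $\eta_v$ be a character of $G_v=\Gal(\bar\QQ_v/\QQ_v)$ with $\eta_v^2=1$.
Put $n(\rho)=\sum_{v\in\Sigma}\dim\Hom_{G_v}(\eta_v,\rho)$.
Then there are infinitely many $E/\QQ$ such that
\begin{itemize}[nosep]
\item $\VV(E)\otimes\bar\QQ_2$ is the direct sum of the orthogonal irreducible representations $\rho$ of $G$ with $n(\rho)$ odd, each taken once;
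\item $E(L)$ is torsion-free;
\item $E(\QQ)$ is infinite if $n(1)$ is odd.
\end{itemize}
\end{thm}

The proof has three parts.
We first calculate the parity of the multiplicities in $\VV(E)$ for a family of curves with square discriminant.
Next we remove, by quadratic twists, everything in $\VV(E)$ that is not forced by parity.
The twists lie in an abelian $2$-extension in which Selmer groups descend exactly, so that a single module over the group ring describes all of them.
The variation of the Cassels--Tate pairing that we need vanishes modulo $2$ for reasons of symmetry, and we recover it by passing through a cyclic quartic field.
Finally, Heegner points give an element of the same group ring, which lets us keep a rational point during the process.

Hilbert's tenth problem for rings of integers was solved by Koymans and Pagano~\cite{KP} and by Alp\"oge, Bhargava, Ho and Shnidman~\cite{ABHS}, using rank stability in quadratic extensions only.
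The closest earlier results to Theorem~\ref{one_thm} are due to Zywina~\cite{Zyw}, who finds curves of stable rank one in every quadratic extension of number fields, and to Mazur and Rubin~\cite{MR}, who treat cyclic extensions of prime degree under a conjecture on $\Sha$.
Ray and Shingavekar~\cite{RS} find many $E/\QQ$ with $E(K)=E(\QQ)$ when $K$ is cyclic of degree $3$ or $5$.
Smith~\cite{Smi} determines the distribution of $2^\infty$-Selmer groups in many twist families.
His results require hypotheses that a Weil restriction need not satisfy; compare Morgan and Paterson~\cite{MP}.

Several of the techniques have earlier sources.
Varying the Cassels--Tate pairing by a Frobenius element in a central extension goes back to Harpaz and Skorobogatov~\cite{HS} and to Smith, and Morgan~\cite{Mor} does so with the kind of primes used here.
Reaching higher descents through iterated differences of twists is Smith's idea~\cite{Smi}.
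Heegner points at these primes were used by Kriz and Li~\cite{KL}, and measures on such Galois groups by Kriz and Nordentoft~\cite{KN}.
Interpolation over group rings, with counting arguments like Lemma~\ref{count_lem}, also occurs in the work on the $2$-converse announced by OpenAI~\cite{OA} and in that of Burungale and Tian~\cite{BT}; we use no converse theorem.
The parity calculation relies on the quadratic forms of Poonen and Rains~\cite{PR} in the manner of Klagsbrun, Mazur and Rubin~\cite{KMR}.

Section~\ref{measure_sec} contains two combinatorial lemmas and Section~\ref{parity_sec} the parity formula.
In Section~\ref{descent_sec} we lower the Selmer rank, and in Section~\ref{heegner_sec} we add the Heegner points.
The theorems above are proved in Section~\ref{mw_sec}, which ends with examples.

\section{Notations}

The field $L$ is finite and Galois over $\QQ$ with group $G$, and $c\in G$ is a complex conjugation.
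We write $G_F$ for the absolute Galois group of $F$ and $G_v$ for that of $\QQ_v$.
Representations $\rho$ of $G$ are taken over $\bar\QQ$, which is embedded in $\mathbb{C}$ and in $\bar\QQ_2$.
We call $\rho$ orthogonal if it can be realised over $\mathbb{R}$.
For a character $\eta$ of $G_v$ put $\langle\rho,\eta\rangle_v=\dim\Hom_{G_v}(\eta,\rho)$.

For $E/\QQ$, let $T$ be the $2$-adic Tate module, $V=T\otimes\QQ_2$ and $e$ the Weil pairing.
The twist by a quadratic character $\chi$ is $E^\chi$.
If $\chi$ is locally trivial at $2$ and at all bad primes, then $w(E^\chi)=\chi(-1)w(E)$.

The groups $H^1_f$ are those of Bloch and Kato~\cite{BK}; for a lattice they are defined as inverse images.
Thus $\VV(E)=H^1_f(L,V)$, and $H^1_f(\QQ,V\otimes Y)=(\VV(E)\otimes Y)^G$ for a $\QQ_2[G]$-module $Y$.
The representation $\VV(E)$ is self-dual by~\cite{DD}.
We put $m_\rho(E)=\dim(\VV(E)\otimes\rho)^G$.
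Monsky~\cite{Mon} proved that $(-1)^{m_1(E)}=w(E)$.

The Pontryagin dual of $B$ is $B^\vee$, and $M^D=M^\vee(1)$ is the Cartier dual of a finite Galois module~$M$.

\section{Measures}\label{measure_sec}

Let $\Gamma$ be a profinite abelian group of exponent dividing $4$.
Put $\Lambda=\ZZ_2[[\Gamma]]$ and $\DD=\Hom(\Gamma,\pm1)$.
We view $\nu\in\Lambda$ as a measure, and write $\nu[U]$ for the mass of an open and closed set $U$ and $\nu(\chi)=\int\chi\,d\nu$.
A homomorphism $\kappa\colon\Gamma\to C$ to a finite group extends to $\kappa\colon\Lambda\to\ZZ_2[C]$.

\begin{lem}\label{count_lem}
Let $k,s\geq1$ and let $C$ be cyclic of order $2$ or $4$.
There is a $\varrho>0$ with the following property.
For all $\nu_1,\dots,\nu_s\in\Lambda$ and all $\kappa_1,\dots,\kappa_n\colon\Gamma\to C$, at least $\varrho2^n$ vectors $u\in\{0,1\}^n$ are such that $\kappa=\prod\kappa_i^{u_i}$ satisfies $\kappa(\nu_j)\equiv\nu_j(1)\pmod{2^k}$ for all $j$.
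\end{lem}
\begin{proof}
We have $\kappa(g)=\prod_i\bigl(1+u_i(\kappa_i(g)-1)\bigr)$, and the augmentation ideal of $(\ZZ/2^k)[C]$ is nilpotent.
So the coefficients of the elements $\kappa(\nu_j)-\nu_j(1)$ are given modulo $2^k$ by at most $4s$ polynomials $P\in\ZZ[u]$ with $P(0)=0$, whose degrees are bounded in terms of $k$.
The integer $\prod_P\binom{P(u)-1}{2^k-1}$ is odd exactly when $2^k$ divides every $P(u)$.
On $\{0,1\}^n$ this product agrees with a multilinear polynomial of degree at most some $d=d(k,s)$.
Its coefficients are integers because its values are, and it is odd at $0$.
A non-zero multilinear polynomial over $\FF_2$ of degree at most $d$ is non-zero at $2^{n-d}$ points or more.
\end{proof}

\begin{lem}\label{fourier_lem}
Let $f,\nu_1,\dots,\nu_s\in\Lambda$ and $k\geq2$.
Suppose that there are arbitrarily large finite subgroups $D_0\subset\DD$ such that, for all independent $\chi_1,\dots,\chi_{k-1}\in D_0$, some $\chi_k\in\DD$ makes $f[\chi_1=\dots=\chi_k=-1]$ odd.
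Then there is a $\chi\in\DD$ with
\[
\nu_j(\chi)\equiv\nu_j(1)\pmod{2^k}\ \text{ for all $j$}\qquad\text{and}\qquad f(\chi)\not\equiv0\pmod{2^{k+1}}.
\]
\end{lem}
\begin{proof}
Choose a finite group $D\supset D_0$ containing a suitable $\chi_k$ for each independent tuple.
Write $\mathbf e(z)=\exp(2\pi iz/2^{k+1})$ and $\mathbb E$ for averages.
Let $F=f+2\sum b_j\nu_j$ with $b_j\in\ZZ$.
The $k$-fold difference of $\chi\mapsto F(\chi)$ in the directions $\chi_1,\dots,\chi_k$ is
\[
\int\chi\prod_i(\chi_i-1)\,dF\equiv2^kf[\chi_1=\dots=\chi_k=-1]\pmod{2^{k+1}}.
\]
The parity of this mass is additive in $\chi_k$.
Applying the Cauchy--Schwarz inequality $k$ times gives
\[
\bigl|\mathbb E_{\chi\in D}\,\mathbf e(F(\chi))\bigr|^{2^k}\leq\mathbb E_{\chi_1,\dots,\chi_{k-1}\in D_0}\,\mathbb E_{\chi_k\in D}\,(-1)^{f[\chi_1=\dots=\chi_k=-1]}\leq\frac{2^k}{|D_0|},
\]
since only dependent tuples contribute.
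Let $Z\subset D$ be the set where the congruences for the $\nu_j$ hold.
Its indicator function is the average of $\mathbf e\bigl(2\sum b_j(\nu_j(\chi)-\nu_j(1))\bigr)$ over $b\in(\ZZ/2^k)^s$.
If $f(\chi)\equiv0\pmod{2^{k+1}}$ on $Z$, it follows that $(|Z|/|D|)^{2^k}\leq2^k/|D_0|$.
For large $D_0$ this contradicts the bound $|Z|/|D|\geq\varrho$ of Lemma~\ref{count_lem}.
\end{proof}

\section{Parity for curves with square discriminant}\label{parity_sec}

In this section $E/\QQ$ has square discriminant, $E(L)[2]=0$ and $\ord_2j(E)\leq0$.
Let $\Sigma_E$ be the set of primes with $\ord_vj(E)<0$.
At such a prime $E$ is the twist of a Tate curve by a character $\eta_{E,v}$ of order at most $2$.

\begin{prop}\label{parity_prop}
If $\rho$ is an orthogonal representation of $G$ of even dimension, then
\[
m_\rho(E)\equiv\dim\rho^c+\sum_{v\in\Sigma_E}\langle\rho,\eta_{E,v}\rangle_v\pmod2.
\]
\end{prop}

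\subsection{Even lattices}

We recall a form of Snaith's induction theorem~\cite{Sna} together with its proof.

\begin{lem}\label{snaith_lem}
An orthogonal representation $\rho$ of even dimension is a $\ZZ$-linear combination of representations induced from two-dimensional orthogonal representations of subgroups.
\end{lem}
\begin{proof}
The group $G$ acts on the manifold of unordered decompositions of $\mathbb R^{2n}$ into orthogonal planes.
This is the quotient of $\mathrm{SO}_{2n}$ by the normaliser of a maximal torus, so it has the rational homology of a point.
Choose an equivariant triangulation in which each stabiliser $G_\sigma$ fixes its simplex $\sigma$ pointwise.
Then $1=\sum(-1)^{\dim\sigma}\Ind_{G_\sigma}^G1$, summed over orbits.
Multiply this by $\rho$ and use that $G_\sigma$ permutes the planes of a decomposition.
\end{proof}

A finite subgroup of $\mathrm O_2$ acts, in a suitable basis, on $\ZZ[\zeta]^2$ preserving the form $xy$, where $\zeta$ is a root of unity.
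Both sides of Proposition~\ref{parity_prop} are additive in $\rho$.
We may therefore suppose that $\rho$ comes from a free module $Y_0$ over the ring of integers $\OO_0$ of a number field, carrying a $G$-invariant quadratic form $Q\colon Y_0\to\OO_0$ whose polar form $b(y,y')=Q(y+y')-Q(y)-Q(y')$ is perfect.

Let $\OO\subset\bar\QQ_2$ be the completion of $\OO_0$, with uniformiser $\pi$, residue field $\FF$ and fraction field $F$.
We enlarge $\OO_0$ whenever convenient.
Put $Y=Y_0\otimes_{\OO_0}\OO$ and $\TT=T\otimes_{\ZZ_2}Y$.
A bar denotes reduction modulo $\pi$, and dimensions are taken over $\FF$.
As the discriminant is a square, $E[2]\otimes\FF=\psi\oplus\psi^{-1}$ for a cubic character $\psi$.
Let $S$ consist of $2$, $\infty$, the bad primes and the primes ramified in $L$.
Let $\cF_v\subset H^1(G_v,\bar\TT)$ be the image of $H^1_f(G_v,\TT)$.
It is its own orthogonal complement for the cup product defined by $e\otimes b$.

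\begin{lem}\label{alt_lem}
We have $m_\rho(E)\equiv\dim\Sel_\cF(\bar\TT)\pmod2$.
\end{lem}
\begin{proof}
The lattice $\TT$ is the $\pi$-adic Tate module of the abelian variety $A=Y_0\otimes_\ZZ E$ over $\QQ$, see~\cite{MRS}.
Since $A(\QQ)[2]=0$, the difference of the two sides is $\dim Z[\pi]$, where $Z$ is the $\pi$-primary part of $\Sha(A/\QQ)$ modulo its divisible subgroup.

Two elements $f,f'\in\Hom(Y_0,\ZZ)$ define a map $A\to E\times E$ over $L$, along which we pull back the Poincar\'e bundle.
This gives a $G$-equivariant homomorphism from $\ZZ$-valued quadratic forms on $Y_0$ to $\operatorname{Pic}(A_L)$.
For $\lambda\in\Hom(\OO_0,\ZZ)$, the form $\lambda\circ Q$ thus yields a Galois-invariant divisor class.
It is represented by a rational divisor, as $A$ has a rational point.
The associated map $\varphi_\lambda$ to the dual variety is given by $\lambda\circ b$.
By a theorem of Tate, see~\cite{PS}, the Cassels--Tate pairing of $z$ with $\varphi z$ vanishes whenever $\varphi$ comes from a rational divisor.

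Now let $\lambda$ generate $\Hom(\OO_0,\ZZ)$ locally at $\pi$.
Then $\varphi_\lambda$ gives a perfect $\OO$-balanced pairing on $Z$.
As $\varphi_\lambda a=\varphi_{a\lambda}$, each $z$ is orthogonal to $\OO z$.
So $Z$ carries a perfect alternating $\OO$-bilinear form, and $\dim Z[\pi]$ is even.
\end{proof}

\subsection{Quadratic forms}

Choose a basis $e_1,e_2$ of $T$.
For $t=e_1\otimes y_1+e_2\otimes y_2$ and $t'=e_1\otimes y_1'+e_2\otimes y_2'$ put
\[
\beta(t,t')=b(y_1,y_2')\,e(e_1,e_2)\in\OO(1),\qquad s(t)=\tfrac12\beta(t,t),\qquad h_\sigma(t)=s(\sigma t)-\sigma s(t).
\]
If $\sigma\in G_\QQ$ has matrix $(a_{ij})$ on $T$, then
$h_\sigma(t)=a_{11}a_{21}Q(y_1)+a_{12}a_{22}Q(y_2)+a_{12}a_{21}b(y_1,y_2)$ in the basis $e(e_1,e_2)$, which is integral.
The cocycle $\beta$ makes $\TT\times\OO(1)$ a central extension of $\TT$ with commutator $e\otimes b$, on which $G_\QQ$ acts by $\sigma(t,a)=(\sigma t,\sigma a+h_\sigma(t))$.
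The connecting map sends a $1$-cocycle $x$ to the $2$-cocycle
\[
q(x)(\sigma,\sigma')=\beta(x_\sigma,\sigma x_{\sigma'})+h_\sigma(x_{\sigma'}).
\]
On cohomology this is a quadratic map whose polar form is the cup product up to sign~\cite[Proposition~2.9]{PR}.
The construction can be reduced modulo $\pi$, giving non-degenerate quadratic forms $q_v\colon H^1(G_v,\bar\TT)\to H^2(G_v,\FF)=\FF$.

By a Lagrangian we mean a subspace of half the dimension on which the quadratic form vanishes.
For two Lagrangians put $d(X,X')=\dim X/(X\cap X')$.
Lagrangians fall into two families, and $d(X,X')$ is even exactly when $X$ and $X'$ lie in the same one; see~\cite[Section~2]{KMR}.

\begin{lem}\label{lagr_lem}
The space $\cF_v$ is Lagrangian.
So is $\cW_v(U)=H^1(G_v,U\otimes\bar Y)$ for every $G_v$-stable line $U\subset E[2]\otimes\FF$.
\end{lem}
\begin{proof}
On $H^1_f(G_v,\TT)$ we have $2q(x)=\pm x\cup x=0$, and $H^2(G_v,\OO(1))$ is $\OO$ or $0$.
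This proves the first claim.

On pure tensors, $s\bigl((a_1e_1+a_2e_2)\otimes y\bigr)=a_1a_2Q(y)$ is integral and well defined modulo $\pi$.
On $U\otimes\bar Y$ it is a quadratic form with polar form $\beta$.
So a cocycle $x$ with values in $U\otimes\bar Y$ has $q(x)(\sigma,\sigma')=s(x_{\sigma\sigma'})-s(x_\sigma)-s(x_{\sigma'})$, which is a coboundary.
Finally $U$ has a stable complement $U'$, and $H^1(G_v,\bar\TT)=\cW_v(U)\oplus\cW_v(U')$ is a sum of two isotropic spaces.
\end{proof}

\subsection{The local terms}

For each $v\in S$ we choose an exact sequence of $G_v$-modules
\begin{equation}\label{filt_eq}
0\to\OO(\alpha_v)\to T\otimes\OO\to\OO(\vartheta_v)\to0.
\end{equation}
For $v\in\Sigma_E$ we use the Tate parametrisation, so that $\vartheta_v=\eta_{E,v}$.
If $2\notin\Sigma_E$, then $E/\QQ_2$ is a quadratic twist of a curve with good ordinary reduction, and we use the formal group.
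At $\infty$, complex conjugation is trivial on $E[2]$, so there is a split sequence with $\vartheta_\infty=1$.
In these three cases $\psi$ is trivial on $G_v$.

At the other $v\in S$, inertia acts through a finite subgroup of $\mathrm{SL}(T)$ that maps to a group of order $3$ in $\mathrm{GL}(E[2])$ with kernel in $\{\pm1\}$.
This subgroup is central in the image of $G_v$, because its $3$-part injects into the abelian group $\Gal(\QQ(E[2])/\QQ)$.
Hence the image of $G_v$ is abelian and~\eqref{filt_eq} exists.
Here $\vartheta_v$ has infinite order by the Weil bounds.
If $\psi$ is non-trivial on $G_v$, then both eigenlines of an element of order $3$ are stable, and we choose $\alpha_v\equiv\psi$.

Tensoring~\eqref{filt_eq} with $Y$ gives $0\to\TT^+\to\TT\to\TT^-\to0$, and $\bar\TT^-\cong\psi^{-1}\otimes\bar Y$ in every case.
A class lies in $H^1_f(G_v,\TT)$ if and only if its image in $H^1(G_v,\TT^-)$ is torsion.
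For $v\neq2$ all classes are torsion.
For $v=2$ this is Greenberg's description of the Kummer image~\cite[Section~2]{Gre}, applied over a finite Galois extension and descended after inverting $2$.
Let $U_v$ be the reduction of $\OO(\alpha_v)$.

\begin{lem}\label{dist_lem}
For $v\in S$ we have $d\bigl(\cF_v,\cW_v(U_v)\bigr)\equiv\dim H^0(G_v,\bar\TT^-)-\rk_\OO H^0(G_v,\TT^-)\pmod2$.
\end{lem}
\begin{proof}
Let $Z$ be the torsion submodule of $H^1(G_v,\TT^-)$ and let $Z_0$ be the kernel of $Z\to H^2(G_v,\TT^+)$.
The left hand side is the dimension of the image of $Z_0$ in $H^1(G_v,\bar\TT^-)$, which is $\dim Z\otimes\FF-\dim(Z/Z_0)\otimes\FF$.
The right hand side is $\dim Z[\pi]=\dim Z\otimes\FF$.
So it suffices to find a perfect alternating form on $Z/Z_0$.
At $\infty$ this module is zero.

Let $v$ be finite and let $\zeta\in H^1(G_v,\OO(\alpha_v\vartheta_v^{-1}))$ be the class of~\eqref{filt_eq}.
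The group $H^0(G_v,\TT^-\otimes F/\OO)$ is dual to $H^2(G_v,\TT^+)$, and it maps onto $Z$ by a connecting map $\partial$.
The pairing $(z,z')\mapsto\zeta\cup b(\partial z,z')\in F/\OO$ on it has left kernel $\partial^{-1}(Z_0)$.
Lift $z$ to $\tilde z\in\TT^-\otimes F$ and put $w_\sigma=\sigma\tilde z-\tilde z\in\TT^-$.
Then
\[
\bigl(\vartheta_v(\sigma)^2-1\bigr)Q(\tilde z)=b(w_\sigma,\tilde z)+Q(w_\sigma)\equiv b(w_\sigma,\tilde z)\pmod\OO.
\]
Hence $b(\partial z,z)$ is a coboundary and the pairing is alternating.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{parity_prop}]
By Poitou--Tate duality and reciprocity for the Brauer group, the global classes unramified outside $S$ have Lagrangian image in $\bigoplus_{v\in S}H^1(G_v,\bar\TT)$.
Put $\cW_v=\cW_v(\psi)$ for $v\in S$.
It follows that
\[
\dim\Sel_\cF(\bar\TT)-\dim\Sel_\cW(\bar\TT)\equiv\sum_{v\in S}d(\cF_v,\cW_v)\pmod2.
\]
If $U_v$ is not the line $\psi$, then $\psi$ is trivial on $G_v$ and $d(\cW_v(U_v),\cW_v)=\dim H^1(G_v,\bar Y)$.
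This number is even, since $\bar Y$ is self-dual of even dimension: use the Euler characteristic formula for finite $v$, while at $\infty$ it is $\dim\bar Y-2\rk(1+c)$.
So Lemma~\ref{dist_lem} gives the parity of each $d(\cF_v,\cW_v)$.

The group $\Sel_\cW(\bar\TT)$ is the direct sum of the Selmer group of $\psi^{-1}\otimes\bar Y$ with zero conditions at $S$ and of its dual Selmer group.
There are no global invariants, so the formula of Greenberg and Wiles~\cite[Theorem~8.7.9]{NSW} shows that its dimension is congruent to $\sum_{v\in S}\dim H^0(G_v,\bar\TT^-)$.
With Lemma~\ref{alt_lem} we obtain $m_\rho(E)\equiv\sum_{v\in S}\dim H^0(G_v,\rho\otimes\vartheta_v)$.
Only $\infty$ and the primes in $\Sigma_E$ contribute.
\end{proof}

\section{Descent for Selmer groups of twists}\label{descent_sec}

From now until the end of Section~\ref{heegner_sec}, $E/\QQ$ is any curve without complex multiplication such that $E(L)[2]=0$.
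The finite set $S$ contains $2$, $\infty$, the bad primes and the primes ramified in $L$.

Call a prime $\ell\notin S$ \emph{silent} if it splits completely in $L$ and $\#\tilde E(\FF_\ell)$ is odd.
Let $\Gamma$ be the Galois group of the maximal abelian extension of $\QQ$ of exponent dividing $4$ in which only silent primes ramify and all places of $S$ split.
We use the notation of Section~\ref{measure_sec}.
Let $I$ be the augmentation ideal of $\Lambda$ and let $*$ be the involution that inverts group elements.
The goal of the section is the following.

\begin{prop}\label{lower_prop}
Suppose that $\bigl(\bigwedge^2\VV(E)\bigr)^G\neq0$, and let $\nu\in\Lambda$ with $\nu(1)\neq0$.
Then there is a $\chi\in\DD$ with $\nu(\chi)\neq0$ and $\dim\VV(E^\chi)<\dim\VV(E)$.
\end{prop}

Fix $\tau$ in a $3$-Sylow subgroup of $G_L$ acting non-trivially on $E[2]$.
It satisfies $\tau^2+\tau+1=0$ on $V$ and is trivial on every Galois $2$-extension of $\QQ$.
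By Chebotarev's theorem, infinitely many silent primes $\ell$ split in $\QQ(\zeta_8,\sqrt[4]p:p\in S)$.
All places of $S$ split in the quartic subfield of $\QQ(\zeta_\ell)$ for such an $\ell$.
So $\Gamma$ maps onto $(\ZZ/4)^n$ for every $n$.

\subsection{Control}

We use the Cassels--Tate pairing as in Morgan and Smith~\cite[Theorem~1.3 and Definition~3.2]{MS}.
Let $\mathcal E\colon0\to M_1\to M\to M_2\to0$ be an exact sequence of finite Galois modules with local conditions, those on $M_1$ and $M_2$ being the inverse image and the image of those on $M$.
There is a pairing $\langle\ ,\ \rangle_{\mathcal E}\colon\Sel(M_2)\times\Sel(M_1^D)\to\QQ/\ZZ$ whose kernels are the images of $\Sel(M)$ and $\Sel(M^D)$.
It is natural in $\mathcal E$ and satisfies $\langle\xi,\eta\rangle_{\mathcal E}=\langle\eta,\xi\rangle_{\mathcal E^D}$.
For cocycles $\xi$ and $\eta$ it is given by
\begin{equation}\label{ct_eq}
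\langle\xi,\eta\rangle_{\mathcal E}=\sum_v\inv_v\bigl((f-f_v)\cup\eta-\varepsilon\bigr).
\end{equation}
Here $f$ is a global cochain lifting $\xi$ to $M$, each $f_v$ is a local cocycle lifting $\xi$ and satisfying the local condition, and $d\varepsilon=df\cup\eta$.

Let $Y$ now be a $\QQ_2[G]$-module, let $\TT$ be any Galois-stable $\ZZ_2$-lattice in $V\otimes Y$ and put $\TT'=\Hom(\TT,\ZZ_2(1))$.
A finite $\Lambda$-module $B$ is a Galois module through $\Gamma$, with trivial action of $G_v$ for $v\in S$.
On $\TT\otimes B$ we take as local condition the image of $H^1_f(G_v,\TT)\otimes B$ for $v\in S$, and the unramified classes elsewhere.
Do the same for $\TT'$ and put
\[
\cS(B)=\Sel(\TT\otimes B),\qquad\cX(B)=\Sel(\TT'\otimes B^\vee)^\vee.
\]
We extend these functors to compact $\Lambda$-modules by inverse limits.

The conditions defining $\Gamma$ are those under which all local norm maps are surjective on $2$-adic completions.
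For odd $p$, the exact control of Selmer groups that results from this is proved in~\cite[Section~6]{VW}.
Here is the form we need at $2$.

\begin{lem}\label{control_lem}
The $\Lambda$-module $X=\cX(\Lambda)$ is finitely generated and $\cX(B)=X\mathbin{\hat\otimes}_\Lambda B$.
An exact sequence $0\to B_1\to B\to B_2\to0$ gives a natural exact sequence
\[
\cS(B)\to\cS(B_2)\xrightarrow{\ \delta\ }\cX(B_1)\to\cX(B).
\]
\end{lem}
\begin{proof}
We may take $B$ finite.
At a silent prime, Frobenius has no non-zero fixed vector on $\TT/2$ or on $\TT'/2$.
By local duality, the Euler characteristic formula and d\'evissage, $\TT\otimes B$ has no cohomology there.
At all other places the local conditions on $\TT\otimes B$ and $\TT'\otimes B^\vee$ are exact annihilators of each other~\cite[Proposition~1.4.3]{Rub}.
A surjection of modules $B$ is surjective on local conditions.
By duality, the condition for a submodule is the inverse image.
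So the Cassels--Tate pairing defines $\delta$ and gives the exact sequence.

Since $\tau-1$ is invertible on $\TT'\otimes B^\vee$, there are no global invariants.
Hence $\Sel(\TT'\otimes-)$ is left exact and $\cX$ is right exact, which gives the formula for $\cX(B)$.
As $\cX(\FF_2)$ is finite, Nakayama's lemma shows that $X$ is finitely generated.
\end{proof}

Choose generators $o_1,\dots,o_n$ of $X$ and let $R\subset\Lambda^n$ be the module of relations.
For $\chi\in\DD$, the module $\cX(\ZZ_2(\chi))=\ZZ_2^n/R(\chi)$ is dual to the Bloch--Kato Selmer group of $\TT'\otimes\chi\otimes\QQ_2/\ZZ_2$.
Therefore
\begin{equation}\label{rank_eq}
\dim\Hom_G\bigl(Y,\VV(E^\chi)\bigr)=n-\rk R(\chi).
\end{equation}

\begin{lem}\label{semi_lem}
There is a $\nu_0\in\Lambda$ with $\nu_0(1)\neq0$ such that $\VV(E^\chi)$ is isomorphic to a subrepresentation of $\VV(E)$ whenever $\nu_0(\chi)\neq0$.
\end{lem}
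\begin{proof}
For each simple $Y$ choose a lattice, and a minor of size $\rk R(1)$ formed from elements of $R$ that is non-zero at $1$.
By~\eqref{rank_eq} the product of these minors will do.
\end{proof}

\subsection{A measure attached to an alternating form}

Suppose that $(\bigwedge^2\VV(E))^G\neq0$ and take $Y=\Hom(\VV(E),\QQ_2)$.
Then $Y$ has a non-zero invariant alternating form $\lambda$.
The identity of $\VV(E)$ is a class in $H^1_f(\QQ,V\otimes Y)$.
We represent it, and all global classes below, by the unique cocycle vanishing at $\tau$.
Call this cocycle $x$, and let $\TT$ be the $\ZZ_2$-span of its values.

The module $\TT$ is finitely generated and Galois-stable.
By Serre's open image theorem $V$ is absolutely irreducible over $L$, so $\TT\otimes\QQ_2=V\otimes Y_1$ for a subspace $Y_1\subset Y$.
An element of $\VV(E)$ vanishing on $Y_1$ is represented by the zero cocycle.
Hence $Y_1=Y$, the module $\TT$ is a lattice and $x\in\cS(\ZZ_2)$.
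Let $\omega$ be a multiple of $e\otimes\lambda$ with $\omega(\TT,\TT)=\ZZ_2(1)$.
This pairing is \emph{symmetric}.

For the sequence $0\to I\to\Lambda\to\ZZ_2\to0$ write $\delta x=\sum o_j\otimes\theta_j$ with $\theta_j\in I$.
By Lemma~\ref{control_lem}, the vector $\theta=(\theta_j)$ lies in $R$.
Let $J\subset I$ be the ideal generated by all $\theta_j$ and $\theta_j^*$.
The same lemma gives an $\tilde x\in\cS(\Lambda/J)$ with $\delta\tilde x=\sum o_j\otimes\theta_j$ in $\cX(J)$.
Its image in $\cS(\ZZ_2)$ differs from $x$ by the image of an element of $\cS(\Lambda)$, so we may assume that $\tilde x$ lifts $x$.

For a finite $\Lambda/J$-module $B$ and $u\in B^\vee$, the Galois-equivariant pairing
\begin{equation}\label{pair_eq}
(t\otimes a,\ t'\otimes a')\longmapsto\omega(t,t')\,u(a^*a')
\end{equation}
defines a map $P_u\colon\TT\otimes\Lambda/J\to\TT'\otimes B^\vee$ that respects local conditions.
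The dual of $u\mapsto P_u\tilde x$ is a map $\cX(B)\to B$, natural in $B$.
It therefore has the form $o_j\otimes a\mapsto y_ja$ for some $y=(y_j)\in\Lambda^n$ independent of $B$.
In particular $y(1)\cdot r(1)=0$ for all $r\in R$.
We put
\[
\mu=y\cdot\theta=\sum_jy_j\theta_j\in J.
\]

\begin{lem}\label{sym_lem}
Let $A$ be a finite commutative ring with involution and $\phi\colon\Lambda\to A$ a continuous homomorphism commuting with $*$.
Let $\fa=\fa^*$ be an ideal with $\fa^2=0$ and $\phi(J)\subset\fa$.
Write $\xi\in\cS(A/\fa)$ for the image of $\tilde x$ and $\mathcal E$ for the tensor product of $\TT$ with $0\to\fa\to A\to A/\fa\to0$.
Then
\[
\langle\xi,P_u\xi\rangle_{\mathcal E}=u(\phi(\mu))\ \text{ for all }u\in\fa^\vee,\qquad\text{and}\qquad\phi(\mu)^*=\phi(\mu).
\]
\end{lem}
\begin{proof}
By naturality $\delta\xi=\sum o_j\otimes\phi(\theta_j)$, and the first formula is the definition of $y$.
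Now let $u\in A^\vee$ and put $u^*(a)=u(a^*)$.
As $\fa^2=0$, the pairing~\eqref{pair_eq} on $\TT\otimes A$ defines a morphism $\mathcal E\to\mathcal E^D$.
Since $\omega$ is symmetric, its transpose is the morphism defined by $u^*$.
Naturality and duality give
\[
\langle\xi,P_{u^*}\xi\rangle_{\mathcal E}=\langle P_u\xi,\xi\rangle_{\mathcal E^D}=\langle\xi,P_u\xi\rangle_{\mathcal E}.
\]
So every $u$ takes the same value on $\phi(\mu)^*$ and on $\phi(\mu)$.
\end{proof}

\begin{lem}\label{vary_lem}
Let $k\geq3$ and let $H=\langle g_0\rangle\times\dots\times\langle g_{k-1}\rangle$ be a quotient of $\Gamma$, where $g_0$ has order $4$ and the other $g_i$ have order $2$.
Put $g=g_0g_1\cdots g_{k-1}$.
If all $\theta_j$ map to zero in $\FF_2[H]$, then there is a $\chi\in\DD$ such that $\mu$ gives odd mass to the set of elements above $g$ on which $\chi=-1$.
\end{lem}
\begin{proof}
Let $W=\TT\otimes\FF_2[H]$ and let $\xi\colon G_\QQ\to W$ be the cocycle obtained from $\tilde x$.
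Its augmentation is $x$ modulo $2$.
By Nakayama's lemma its values generate $W$ over $\FF_2[H]$.
Let $\Omega_0$ be the Galois extension cut out by $L$, $E[2]$, $\TT/2$ and $x$ modulo $2$.
It is unramified outside $S$, so its compositum $\Omega_1$ with the field of $H$ has group $\Gal(\Omega_0/\QQ)\times H$.

We claim that the Galois submodule $W_1=\xi(G_{\Omega_1})$ contains $IW$.
Modulo $W_1$, the cocycle $\xi$ factors through $\Gal(\Omega_1/\QQ)$.
Each $h\in H$ is central there, so $(\sigma-1)\xi(h)=(h-1)\xi(\sigma)$ in $W/W_1$ for all $\sigma$.
Taking $\sigma=\tau$ gives $\xi(h)=0$.
Then $h-1$ kills every $\xi(\sigma)$ in $W/W_1$, and the claim follows.

Define $[\ ,\ ]\colon W\times W\to\FF_2$ by~\eqref{pair_eq} with $u$ the coefficient of $g$.
Choose $t,t'\in\TT$ with $\omega(t,t')$ odd, and put $w_1=t\otimes(1+g_1)$ and $w_2=t'\otimes g(1+g_2)$.
The element $g(1+g_1)(1+g_2)$ involves $g$ but not $g^{-1}$, because $g_0$ has order $4$.
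Hence $[w_1,w_2]=1$ and $[w_2,w_1]=0$.
By the claim there are $\sigma_i\in G_{\Omega_1}$ with $\xi(\sigma_i)=w_i$.
Let $\sigma_0$ be their commutator, so that $\xi(\sigma_0)=0$.

The cup product $\xi\cup\xi$ with respect to the transpose of $[\ ,\ ]$ is locally trivial everywhere, since it pairs a local condition with its annihilator.
By the Hasse principle for the Brauer group it equals $d\gamma$ for a cochain $\gamma\colon G_\QQ\to\FF_2$.
Comparing $\gamma(\sigma_1\sigma_2)$ with $\gamma(\sigma_2\sigma_1)$ gives $\gamma(\sigma_0)=[w_1,w_2]+[w_2,w_1]=1$.
The zeros of $\xi$ form a subgroup, on which $\gamma$ is a homomorphism.
Thus $\gamma(\tau)=0$, and
\[
\xi(\tau\sigma_0)=0,\qquad\gamma(\tau\sigma_0)=1.
\]

Let $\Omega\supset\Omega_1$ be a finite Galois extension of $\QQ$ through which $\xi$ and $\gamma$ factor.
Let $S_1$ consist of $S$ and the primes ramified in $\Omega$.
Choose a prime $\ell\notin S_1$ with Frobenius $\tau\sigma_0$ in $\Omega(\zeta_8,\sqrt p:p\in S_1)$.
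This element acts trivially on $L$ and on all quadratic fields, and with order $3$ on $E[2]$.
So $\ell$ is silent and, by quadratic reciprocity, every place of $S_1$ splits in $\QQ(\sqrt\ell)$.
Let $\chi\in\DD$ be the character of this field; in cup products we write it additively.

Apply Lemma~\ref{sym_lem} to $A=\FF_2[H\times\langle g_k\rangle]$, where $\langle g_k\rangle=\Gal(\QQ(\sqrt\ell)/\QQ)$, with $\fa=(1+g_k)A$ and $u$ the coefficient of $gg_k$.
The parity of the mass in question is $\langle\xi,P_u\xi\rangle$.
In~\eqref{ct_eq} take $f=\xi$, using $\FF_2[H]\subset A$.
Then $df=(1+g_k)\,\chi\cup\xi$, and we may take $\varepsilon=\chi\cup\gamma$.
At $v\in S_1$ the character $\chi$ vanishes, so we can take $f_v=f$ and the local term is zero.
Outside $S_1\cup\{\ell\}$ all cochains are unramified and the term is again zero.
On $G_\ell$ the cocycle $\xi$ vanishes, so we take $f_\ell=f=0$.
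There $\gamma$ is the unramified quadratic character and $\chi$ is ramified, so $\inv_\ell(\chi\cup\gamma)\neq0$.
\end{proof}

\subsection{Lowering the rank}

\begin{proof}[Proof of Proposition~\ref{lower_prop}]
Replace $\nu$ by $\nu\nu_0$, with $\nu_0$ as in Lemma~\ref{semi_lem}.
Choose $r_1,\dots,r_m\in R$ whose values at $1$ form a basis of $R(1)\otimes\QQ_2$.
Let $k_0$ be the valuation of a non-zero $m\times m$ minor of the $r_i(1)$.
Fix $k\geq k_0+3$ with $k>\ord_2\nu(1)$.
Let $\mathcal M\subset\Lambda$ be the finite set consisting of $\nu$ and the entries of $\theta$, $y$ and all $r_i$.

Let $C=\langle g_0\rangle$ be cyclic of order $4$.
Lemma~\ref{count_lem}, applied to many independent quartic characters, gives a surjection $\kappa\colon\Gamma\to C$ with $\kappa(z)\equiv z(1)\pmod{2^k}$ for all $z\in\mathcal M$.
For $z\in\Lambda$ and $h\in C$, let $z_h$ be the restriction of the measure $z$ to $\kappa^{-1}(h)$.

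We check that $f=\mu_{g_0}$ satisfies the hypothesis of Lemma~\ref{fourier_lem}.
The $\theta_j$ map to zero in $\FF_2[C]$.
Suppose that they map to zero in $\FF_2[H]$ for some finite quotient $H$ of $\Gamma$.
For each $j$ and each $h\in H$, the parity of the $\theta_j$-mass of the set above $h$ on which $\chi=-1$ is additive in $\chi\in\DD$.
As $\DD$ is infinite, these finitely many homomorphisms have a common zero $\chi$ that does not factor through $H$.
Then the $\theta_j$ map to zero in $\FF_2[H\times\{\pm1\}]$.
Repeating this yields arbitrarily large quotients $C\times\{\pm1\}^d$ with the same property.
Take for $D_0$ the character group of the second factor, and apply Lemma~\ref{vary_lem} to the quotient defined by $\kappa,\chi_1,\dots,\chi_{k-1}$.

Lemma~\ref{fourier_lem} now provides a $\chi\in\DD$ with
\[
z_h(\chi)\equiv z_h(1)\pmod{2^k}\ \text{ for }z\in\mathcal M,\ h\in C,\qquad\mu_{g_0}(\chi)\not\equiv0\pmod{2^{k+1}}.
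\]
The ring homomorphism $\phi\colon\Lambda\to\ZZ_2[C]$ given on $\Gamma$ by $\chi\kappa$ sends $z$ to $\sum_hz_h(\chi)h$.
Hence $\phi(z)\equiv z(1)\pmod{2^k}$ for $z\in\mathcal M$, and in particular $\phi(J)\subset2^k\ZZ_2[C]$.
Lemma~\ref{sym_lem}, with $A=(\ZZ/2^{2k})[C]$ and $\fa=2^kA$, shows that $\mu_{g_0}(\chi)\equiv\mu_{g_0^{-1}}(\chi)\pmod{2^{2k}}$.
Let $\chi'\in\DD$ be the composite of $\phi$ with $g_0\mapsto-1$.
Then
\[
\mu(\chi)-\mu(\chi')=2\mu_{g_0}(\chi)+2\mu_{g_0^{-1}}(\chi)\equiv4\mu_{g_0}(\chi)\not\equiv0\pmod{2^{k+3}}.
\]
After replacing $\chi$ by $\chi'$ if necessary, we have $\mu(\chi)\not\equiv0\pmod{2^{k+3}}$, while $z(\chi)\equiv z(1)\pmod{2^k}$ for all $z\in\mathcal M$.

It follows that $\nu(\chi)\neq0$, so $\VV(E^\chi)$ embeds in $\VV(E)$.
Suppose that they are isomorphic.
Then $R(\chi)$ has rank $m$ by~\eqref{rank_eq}.
The $r_i(\chi)$ still have a minor of valuation $k_0$, and $\theta(\chi)\equiv0\pmod{2^k}$.
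By Cramer's rule $\theta(\chi)=\sum a_ir_i(\chi)$ with $a_i\in2^{k-k_0}\ZZ_2$.
As $y(\chi)\cdot r_i(\chi)\equiv y(1)\cdot r_i(1)=0\pmod{2^k}$, we find that $2^{2k-k_0}$ divides $\mu(\chi)$.
This is a contradiction, since $2k-k_0\geq k+3$.
\end{proof}

\section{Heegner points}\label{heegner_sec}

\begin{lem}\label{heegner_lem}
Suppose that $L(E,s)$ has a simple zero at $s=1$.
After enlarging $S$, there is a $\nu\in\Lambda$ with $\nu(1)\neq0$ such that $E^\chi(\QQ)$ is infinite for every $\chi\in\DD$ with $\nu(\chi)\neq0$.
\end{lem}

We use~\cite[Theorem~B]{FH} in the following form.
Among the quadratic twists of $E$ with prescribed local behaviour at $S$, which all have the same root number, infinitely many have analytic rank $0$ if it is $+1$, and infinitely many have analytic rank $1$ if it is $-1$.

\begin{proof}
Choose an imaginary quadratic field $\mathcal K$ in which $3$ and all primes of $S$ split, such that the corresponding twist has analytic rank $0$.
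Add its ramified primes to $S$.
For a square-free product $n$ of silent primes, let $P_n\in E(\mathcal K[n])$ be the Heegner point over the ring class field of conductor $n$, chosen compatibly.
For a silent $\ell\nmid n$, the trace of $P_{n\ell}$ to $\mathcal K[n]$ is $a_\ell P_n$ if $\ell$ is inert in $\mathcal K$.
If $\ell$ splits, it is $(a_\ell-\sigma-\sigma')P_n$, where $\sigma$ and $\sigma'$ are the two Frobenius elements~\cite[Proposition~3.10]{Dar}.

By genus theory $\mathcal K[n]$ contains the compositum $F_n$ of the quadratic fields of conductor $\ell\mid n$.
Let $Q_n$ be the trace of $P_n$ to $F_n$, and let $\Delta$ be the Galois group of $\bigcup F_n$.
As $a_\ell$ is odd, there is a unit $u_\ell\in\ZZ_2[[\Delta]]$ such that $Q_{n\ell}$ has trace $u_\ell Q_n$ for all $n$ prime to $\ell$.
So the points $\prod_{\ell\mid n}u_\ell^{-1}Q_n\in E(F_n)\otimes\ZZ_2$ are compatible under traces.
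They give a compatible system $Q_F\in E(F)\otimes\ZZ_2$, where $F$ runs through the fields cut out by finite subgroups of $\DD$.

The trace of $P_1$ to $\mathcal K$ has infinite order by Gross and Zagier~\cite{GZ}, and the twist of $E$ by $\mathcal K$ has rank $0$ by Kolyvagin~\cite{Kol}.
Hence $Q_1\in E(\QQ)$ has infinite order.
The fields $F$ embed compatibly in $\QQ_2$.
With a non-zero multiple $\log\colon E(\QQ_2)\to\ZZ_2$ of the formal logarithm, the elements $\sum_{g\in\Gal(F/\QQ)}\log(gQ_F)\,g$ define a measure on $\Gamma/\Gamma^2$.
Lift it to $\nu\in\Lambda$.
Then $\nu(1)=\log Q_1\neq0$.
If $\nu(\chi)\neq0$, then the $\chi$-part of $E(F)\otimes\QQ_2$ is non-zero.
\end{proof}

\begin{prop}\label{twist_prop}
There is a quadratic character $\chi$, trivial at every place of $S$, such that $\VV(E^\chi)\otimes\bar\QQ_2$ is a sum of distinct orthogonal irreducible representations, and such that $E^\chi(\QQ)$ is infinite if $w(E)=-1$.
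\end{prop}
\begin{proof}
If $w(E)=1$, put $\nu=1$.
Otherwise pass first to a twist of analytic rank $1$ that is trivial at $S$, add its bad primes to $S$, and take $\nu$ from Lemma~\ref{heegner_lem}.
Among the $\chi\in\DD$ with $\nu(\chi)\neq0$, choose one with $\dim\VV(E^\chi)$ minimal.

Let $\Gamma'$ be the group attached to $E^\chi$ and to the union of $S$ with the primes ramified in $\chi$.
It is a quotient of $\Gamma$.
The image $\nu'$ of the measure $\chi\nu$ on $\Gamma'$ satisfies $\nu'(\chi')=\nu(\chi\chi')$.
By minimality, Proposition~\ref{lower_prop} applied to $E^\chi$ and $\nu'$ gives $(\bigwedge^2\VV(E^\chi))^G=0$.
A self-dual representation with this property has no symplectic constituent, no non-self-dual constituent and no repeated constituent.
\end{proof}

\section{The Mordell--Weil groups}\label{mw_sec}

\begin{proof}[Proof of Theorem~\ref{galois_thm}]
Choose a prime $v_0\notin\Sigma$, unramified in $L$, with Frobenius $c$.
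Put $\eta_{v_0}=1$ and $\Sigma'=\Sigma\cup\{v_0\}$.
Choose two primes $p_1,p_2\equiv1\pmod3$ outside $\Sigma'$ and unramified in $L$.
As $-1728$ is a non-zero square modulo $p_i$, there are infinitely many $t\in\QQ$ with odd numerator and exact denominator $\prod_{v\in\Sigma'}v$ such that $j=t^2+1728$ has valuation $1$ at $p_1$ and $p_2$.
The curve
\[
E\colon\ y^2=x^3-3jx+2jt
\]
has discriminant $(1728j)^2$ and invariant $j$.
So $\Sigma_E=\Sigma'$ and $\ord_2j\leq0$.
Since $j$ is not integral, $E$ has no complex multiplication.
The reduction at $p_i$ is of type II, so $E(L_w)$ is a pro-$p_i$ group for $w\mid p_i$.
Hence $E(L)$ is torsion-free.
All these properties are preserved by quadratic twists that are trivial at $p_1$ and $p_2$.

After such a twist we have $\eta_{E,v}=\eta_v$ for all $v\in\Sigma'$.
Twisting if necessary by an odd character that is trivial at $2$ and at the bad primes, we also get $w(E)=(-1)^{n(1)}$.
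Finally replace $E$ by the twist from Proposition~\ref{twist_prop}, which changes none of this.
Since $\langle\rho,\eta_{v_0}\rangle_{v_0}=\dim\rho^c$, Proposition~\ref{parity_prop} gives $m_\rho(E)\equiv n(\rho)$ for orthogonal $\rho$ of even dimension.
This congruence holds for $\rho=1$ by Monsky's theorem, and hence for all orthogonal $\rho$.
Proposition~\ref{twist_prop} now gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{zero_thm} and~\ref{one_thm}]
Let $L$ be the Galois closure of $K$ and $H=\Gal(L/K)$.
The $2^\infty$-Selmer group of $E/K$ has corank $\dim\VV(E)^H$.
Theorem~\ref{zero_thm} is therefore the case $\Sigma=\emptyset$ of Theorem~\ref{galois_thm}.

If $v$ has only one place in $K$, take $\Sigma=\{v\}$ and $\eta_v=1$.
As $G_v$ is transitive on $G/H$, we have $n(\Ind_H^G1)=1=n(1)$.
So $n(\rho)=0$ for all non-trivial irreducible $\rho$ with $\rho^H\neq0$, and $\dim\VV(E)^H=1$.
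Since $E(\QQ)$ is infinite, both ranks are $1$ and $\Sha(E/K)[2^\infty]$ is finite.
For $P\in E(K)$ and $\sigma\in G$, the point $\sigma P-P$ is torsion and hence zero.
Thus $E(K)=E(\QQ)\cong\ZZ$.
In the two special cases named in the theorem, $G$ contains a cycle of length $[K:\QQ]$, so some prime is inert in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{signs_thm}]
For (a), it suffices to find $\Sigma$ and $\eta_v$ with $w(E_0,\rho)=(-1)^{n(\rho)}$ for all orthogonal $\rho$; then we conclude as in the previous proof.
For $g\in G$, the multiplicity of $+1$ or of $-1$ as an eigenvalue of $\rho(g)$ has the form $\langle\rho,\eta\rangle_v$ for infinitely many unramified primes $v$.
If $E_0$ is semistable, then~\cite[Theorem~2]{Roh} gives $w(E_0,\rho)=(-1)^{\dim\rho^c+\sum\langle\rho,\eta_{E_0,v}\rangle_v}$, with the sum over the bad primes, and this is of the required form.
If the decomposition group at a place is generated by $g$, then the local root number is a multiplicative function of $\rho|_{\langle g\rangle}$ that is trivial on all sums $\chi+\bar\chi$.
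Its exponent is therefore a combination of the two multiplicities above.

In (b) the assumptions give $\VV(E)=E(L)\otimes\QQ_2$ and $(-1)^{m_\rho(E)}=w(E,\rho)$ for orthogonal $\rho$.
So a curve of rank $1$ over both fields has the right signs.
Conversely, let $E_0$ have the right signs, and let $S_0$ consist of $2$ and the primes ramified in $L$.
Choose distinct primes $v_g\notin S_0$ with Frobenius $g$, one for each $g\in G$.
Choose $E$ close to $E_0$ at $S_0$, with multiplicative reduction at each $v_g$ and with reduction of type II at one further prime outside $S_0$.
Then $E$ has no complex multiplication and $E(L)[2]=0$.
Close curves have isomorphic local $\ell$-adic representations~\cite{Kis}, so the formula for the root number of an unramified twist gives
\[
\frac{w(E,\rho)}{w(E_0,\rho)}=\Bigl(\frac{w(E)}{w(E_0)}\Bigr)^{\dim\rho}\det\rho(N'N_0').
\]
Here $N'$ and $N_0'$ are the parts of the conductors prime to $S_0$, and $\det\rho$ is viewed as a Dirichlet character.

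Let $g\in G$ lift the Artin symbol of $N'N_0'$.
A twist that is ramified at $v_g$, and trivial at $S_0$ and at the other bad primes, multiplies $N'$ by $v_g$ times a square.
This removes the last factor.
A further twist, trivial at $S_0$ and at all bad primes, achieves $w(E)=-1$.
Now $E$ has the right signs, and so does its twist from Proposition~\ref{twist_prop}.
That twist has rank $1$ over $\QQ$ and over $K$.
\end{proof}

\subsection{Examples}

\begin{enumerate}[label={\textbf{Example~\Alph*)}},wide]
\item Theorem~\ref{one_thm} applies to every field generated by a root of an Eisenstein polynomial, such as $\QQ(\sqrt[n]2)$ or $\QQ(\zeta_{p^n})$, and to every cyclic field.

\item Its conclusion can hold even if every prime has several places in $K$.
If $G$ has odd order, then $1$ is its only orthogonal irreducible representation, and any $\Sigma=\{v\}$ with $\eta_v=1$ will do in Theorem~\ref{galois_thm}.
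If $G$ is doubly transitive on the embeddings of $K$, it is enough that $v$ has an odd number of places in $K$.

\item Let $K$ be Galois with group $S_3$.
If some decomposition group is not cyclic, then Theorem~\ref{one_thm} applies.
Otherwise $n(\rho)$ is even for the sum $\rho$ of the three irreducible representations, whatever $\Sigma$ and the $\eta_v$ are.
By the proof of Theorem~\ref{signs_thm}(a), no curve then has the right signs.

\item Let $G=A_5$ and suppose that all decomposition groups are cyclic.
Take $\Sigma=\{v\}$ with Frobenius of order $5$ and $\eta_v=1$.
We obtain curves with $\VV(E)\otimes\bar\QQ_2=1\oplus\rho_3\oplus\rho_3'\oplus\rho_5$, where the index is the dimension.
They have rank $1$ over the quintic subfields and Selmer corank $2$ over the sextic ones.
The latter is forced by signs, because $n(\rho_5)\equiv n(1)\pmod2$ for all choices.
For such obstructed fields, our method does not decide whether some curve has the same positive rank, larger than $1$, over $\QQ$ and over $K$.
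\end{enumerate}

\end{document}
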